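\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}
\newtheorem{lemm}[theor]{Lemma}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lb}{\mathbb L}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Cb}{\bar{\boldsymbol C}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

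\title[Elastic fluctuations of hard-sphere crystals]{Elastic fluctuations of hard-sphere crystals\\in the close-packing limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
As a hard-sphere crystal approaches close packing, the rescaled displacements of the spheres become uniformly distributed in a convex polytope, introduced by Salsburg and Wood in 1962. This model has no harmonic approximation, yet it is predicted to fluctuate like an elastic solid. We prove this for the triangular crystal of disks and the face-centered cubic crystal of spheres. The mean square displacement is bounded uniformly in the system size in dimension three, and is of logarithmic order in dimension two. The thermodynamic limit exists, and its scaling limit is the Gaussian field of linear elasticity, with a finite and positive definite elasticity tensor. The proof regards touching spheres as stiff inclusions and adapts the surgery of two-scale expansions that Duerinckx and Gloria developed for rigid suspensions.

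\bigskip\noindent
{\sc MSC-class:} 82B21; 60F05; 35B27; 74Q05; 52A23.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We first describe the model. Let $d\in\{2,3\}$, let $p_0=0,p_1,\ldots,p_d$ be the vertices of a regular simplex with unit edges, and set $\Lb:=\Z p_1+\ldots+\Z p_d$. This is the triangular lattice if $d=2$ and the face-centered cubic lattice if $d=3$. The balls of unit diameter centered on $\Lb$ form a close packing, in which the ball at $x$ touches those at $x\pm\tau$ for
\[\tau\in\Rc:=\{p_j-p_i:0\le i<j\le d\}.\]
A pair $e=(x_e,x_e+\tau_e)$ with $\tau_e\in\Rc$ is called a \emph{bond}. We impose periodicity, $\T_N:=\Lb/N\Lb$, and give the balls some room by dilating the period by a factor $1+h$. Up to a common translation, their centers can be written as
\begin{equation}\label{eq:X}
X(x)=(1+h)x+hu(x),\qquad u:\T_N\to\R^d,\qquad\sum_xu(x)=0.
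\end{equation}
The two balls of a bond $e=(x,x+\tau)$ do not overlap if and only if
\begin{equation}\label{eq:hard}
g_e(u)+\tfrac h2|\tau+u(x+\tau)-u(x)|^2\ge0,
\end{equation}
where the \emph{gap} $g_e$ and the elongation $D_e$ are given by
\[g_e(u):=1+D_eu,\qquad D_eu:=\tau\cdot(u(x+\tau)-u(x)).\]
In the close-packing limit $h\downarrow0$, the equilibrium state of the crystal thus becomes the uniform probability measure $\mu_N$ on the polytope
\begin{equation}\label{eq:K}
K_N:=\Big\{u:\T_N\to\R^d~:~\sum_xu(x)=0,~~g_e(u)\ge0\text{ for all bonds $e$}\Big\}.
\end{equation}

\medskip
This polytope goes back to Salsburg and Wood~\cite{SW} and is the standard model of the hard-sphere solid at high pressure, see also~\cite{SS69}. It contains no small parameter and no energy to expand, so any stiffness it has is entropic. It is nevertheless expected to be elastic. Stillinger and Salsburg~\cite{SS67} estimated its elastic constants by a formal expansion. The simulations of Young and Alder~\cite{YA} indicate that mean square displacements stay bounded for spheres and grow logarithmically for disks. Elser~\cite{Elser} used Gaussian phonons to compare the entropies of different stackings. We establish two parts of this picture.
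\begin{enumerate}[(I)]
\item We determine the order of the displacements: $\E|u(0)|^2\simeq1$ if $d=3$ and $\E|u(0)|^2\simeq\log N$ if $d=2$, cf.~Theorem~\ref{th:var}.
\smallskip\item We show that $\mu_N$ converges as $N\uparrow\infty$, and that the limit rescales to the Gaussian field of a linear elastic medium, cf.~Theorems~\ref{th:lim} and~\ref{th:clt}.
\end{enumerate}

\medskip
Let us review what is known. Richthammer~\cite{Ri} proved a logarithmic lower bound on the mean square displacement of hard disks. Ga\'al~\cite{Ga14,Ga20} used geometric rigidity to prove orientational order in defect-free crystals of disks and spheres. For~\eqref{eq:K}, rigidity controls the increments of $u$ and gives $\E|u(0)|^2\lesssim N^2$. We know of no better upper bound in the literature, and of no scaling limit.

More is known for soft or scalar models. For uniformly convex gradient fields, Naddaf and Spencer~\cite{NS} obtained a Gaussian limit by homogenizing the Helffer--Sj\"ostrand equation~\cite{HS}, see also~\cite{GOS,AW}. Smooth elastic interactions at low temperature are treated by renormalization in~\cite{ABKM}. For scalar heights, uniform convexity has been relaxed in several directions~\cite{MaP,Dario,Sellke,BCS}. The closest result with pure hard constraints is the recent free field limit of uniform Lipschitz heights on the triangular lattice~\cite{OAI}, which is scalar and two-dimensional. None of these results covers~\eqref{eq:K}, where the field is vector-valued and each constraint sees a single component of an increment, from one side.

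\medskip
Our starting point is a link with suspensions. On a polytope, the Helffer--Sj\"ostrand equation is posed for velocity fields $w=w(x;u)$ subject to
\begin{equation}\label{eq:rigid}
D_ew=0\qquad\text{whenever $g_e(u)=0$}.
\end{equation}
This is a discrete form of the rigidity constraint $\D(w)=0$ inside the particles of a suspension, with clusters of touching spheres as the particles. In their homogenization theory for suspensions, Duerinckx and Gloria~\cite{DG} reconcile two-scale expansions with that constraint by truncating the slowly varying factors so that they become constant on the inclusions. We carry this idea over to~\eqref{eq:rigid}, together with the practice of requiring estimates only above a random minimal radius. We do not use their quantitative corrector bounds. Three difficulties have no counterpart in~\cite{DG}:
\begin{enumerate}[\quad---]
\item the inclusions are neither separated nor known to be mixing, and we control their size by convexity and entropy arguments;
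\smallskip\item there is no fluid between the inclusions, so the energy contains no spatial derivative, and ellipticity must be recovered from the network of mean contact forces;
\smallskip\item the inclusions depend on $u$, which is also the variable of differentiation, so the truncation must be regular in $u$.
\end{enumerate}

Several other ideas are borrowed. Our truncation is an infinitesimal version of the deformations of Richthammer~\cite{Ri} and Mi{\l}o\'s and Peled~\cite{MiP}. That fluctuations of the environment can restore ellipticity was exploited by Dario~\cite{Dario}, following Mourrat and Otto~\cite{MO}. The subadditive Neumann problem follows~\cite{AS,AW}. The transport argument of Section~\ref{sec:lim} is modeled on~\cite{FMP}, and the final step is Stein's integration by parts.

\subsection*{Notation}
\begin{enumerate}[\quad$\bullet$]
\item Constants $C\ge1$ depend only on $d$, and so do those implicit in $\lesssim,\simeq,\ll,\gg$. Subscripts indicate further dependence. We always assume $N\gg1$.
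\item Distances in $\Lb$ and $\T_N$ refer to the supremum norm $\|\cdot\|$ in the basis $(p_j)$. A box is a set $B_R(x):=\{y:\|y-x\|\le R\}$, and $B_R:=B_R(0)$. We write $e\subset\Lambda$ if both ends of $e$ lie in $\Lambda$. Paths are self-avoiding and follow bonds.
\item The matrix $\nabla u(x)$ is defined by $\nabla u(x)p_j=u(x+p_j)-u(x)$. For a field $\varphi$ on $\R^d$, $\D(\varphi)$ is the symmetric part of $\nabla\varphi$. A rigid motion is an affine field with skew-symmetric gradient.
\item Each symmetric matrix is uniquely written as $S=\sum_{\tau\in\Rc}S_\tau\,\tau\otimes\tau$.
\item Random variables are functions of $u$ that are invariant under the addition of constants. They are local if they depend on finitely many increments. We write $\partial_y$ for the derivative with respect to $u(y)$, and $\|\cdot\|_q$ for the $L^q$ norm in probability.
\end{enumerate}

\section{Main results}

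\subsection{The close-packing limit}
Let $K_N^h$ be the connected component of $0$ in the set of all $u$ for which the balls centered at~\eqref{eq:X} do not overlap. The reduction of~\cite{SW} can be quantified as follows.

\begin{lemm}[Polytope approximation]\label{lem:poly}
If $hN^{d+1}\ll1$, then
\[K_N\subset K_N^h\subset(1+ChN^{d+1})K_N.\]
\end{lemm}

Since $K_N$ has dimension $d(N^d-1)$, the uniform measures on $K_N^h$ and $K_N$ are $O(hN^{2d+1})$-close in total variation. If $hN^{2d+1}\le1$, they also give comparable second moments to linear functionals. Hence Theorem~\ref{th:var} holds for actual hard spheres when $hN^{2d+1}\le1$, and Theorem~\ref{th:lim} when $hN^{2d+1}\to0$.

\subsection{Displacement estimates}
For $k$ in the dual group $\frac{2\pi}N\Lb^*/2\pi\Lb^*$, let $|k|$ be the distance to $2\pi\Lb^*$ and set $\hat u(k):=N^{-d/2}\sum_xe^{-ik\cdot x}u(x)$.

\begin{theor}[Displacement estimates]\label{th:var}
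Under $\mu_N$, we have for all $a:\T_N\to\R^{d\times d}$ and $k\ne0$,
\begin{equation}\label{eq:var}
\E\Big[\Big(\sum_xa(x):\nabla u(x)\Big)^2\Big]\lesssim\sum_x|a(x)|^2,\qquad\E|\hat u(k)|^2\simeq|k|^{-2}.
\end{equation}
In particular, for all $x\ne0$,
\[\E|u(0)|^2\simeq\begin{cases}1&:~d=3,\\\log N&:~d=2,\end{cases}\qquad
\E|u(x)-u(0)|^2\simeq\begin{cases}1&:~d=3,\\\log(1+\|x\|)&:~d=2.\end{cases}\]
\end{theor}

\subsection{Thermodynamic limit and phonons}
Fix a box $\Lambda$ and the values of $u$ outside $\Lambda$. The values of $u|_\Lambda$ for which all gaps are nonnegative form a bounded polytope $K_\Lambda\subset(\R^d)^\Lambda$. A law on fields $u:\Lb\to\R^d$ modulo constants is a \emph{Gibbs measure} if, for every box $\Lambda$, the conditional law of $u|_\Lambda$ is uniform on $K_\Lambda$.

\begin{theor}[Thermodynamic limit]\label{th:lim}
As $N\uparrow\infty$, the law of the increments of $u$ under $\mu_N$ converges, locally in total variation, to a stationary ergodic Gibbs measure $\mu$.
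\end{theor}

For $f\in C_c^\infty(\R^d)^{d\times d}$ and $\e>0$, set
\[F_\e(f):=c_\e\sum_{x\in\Lb}f(\e x):\nabla u(x),\qquad c_\e^2:=\e^d\,|\det(p_1,\ldots,p_d)|.\]

\begin{theor}[Gaussian phonons]\label{th:clt}
There is a positive definite symmetric linear map $\Cb$ on symmetric matrices, given by the cell formula of Proposition~\ref{prop:cell}, with the following property. Under $\mu$, for all $f\in C_c^\infty(\R^d)^{d\times d}$, the variable $F_\e(f)$ converges as $\e\downarrow0$, in law and with all moments, to a centered Gaussian with variance
\[\Sigma(f):=\sup_{\varphi\in C_c^\infty(\R^d)^d}\int_{\R^d}\big(2f:\nabla\varphi-\D(\varphi):\Cb\D(\varphi)\big).\]
\end{theor}

By linearity, the convergence holds jointly for finitely many test functions. Thus $\e c_\e^{-1}u(\cdot/\e)$ converges, modulo constants, to the Gaussian field with formal density $\exp(-\frac12\int\D(\varphi):\Cb\D(\varphi))$.

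\begin{rem}
These results concern the close-packing limit and do not prove crystallization at a fixed density. We give no rate in Theorem~\ref{th:clt}, and we do not identify $\Cb$ with a second derivative of the entropy.
\end{rem}

\section{A stochastic Korn inequality}

Here we prove the coercivity estimate on which everything else rests. We work under $\mu_N$, and boxes have radius at most $N/4$. Let $\Lambda$ be a box or the torus, with $K_{\T_N}:=K_N$, and let $\E_\Lambda$ denote the average over $K_\Lambda$. A random field $w:\Lambda\to\R^d$ is \emph{admissible in $\Lambda$} if it almost surely belongs to $H^1(K_\Lambda)$ and satisfies~\eqref{eq:rigid}, in the sense of traces, for all $e\subset\Lambda$. Its energy is
\[\Ec_\Lambda(w):=\E|\partial w|^2,\qquad|\partial w|^2:=\sum_{x\in\Lambda}|\partial w(x)|^2,\qquad|\partial w(x)|^2:=\sum_{y\in\Lambda}|\partial_yw(x)|^2.\]
By Fubini's theorem, admissibility is inherited by smaller boxes. The energy is superadditive over disjoint boxes.

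\begin{thm}[Stochastic Korn inequality]\label{th:korn}
There is a stationary random field $r_*\ge1$ with the following properties. For $R\le N/4$, the event $\{r_*(x)=R\}$ is determined by the increments in $B_{R+1}(x)$, by a rule independent of $N$, and
\begin{equation}\label{eq:tail}
\Pm(r_*(x)>R)\lesssim e^{-R/C}.
\end{equation}
For a box $Q$, let $\theta_e^Q$ be the indicator of $\{B_{r_*(x_e)}(x_e)\subset Q\}$, and let $\theta_e^Q:=1$ for $Q=\T_N$. Then all $w$ admissible in $Q$ satisfy
\begin{equation}\label{eq:korn}
\sum_e\|\theta_e^QD_ew\|_{3/2}^2\lesssim\Ec_Q(w).
\end{equation}
For boxes, we also have $\E_Q|\theta_e^QD_ew|^2\lesssim_Q\E_Q|\partial w|^2$ almost surely.
\end{thm}

\subsection{Preliminary}

\subsubsection{Rigidity of the lattice}
A \emph{cell} is a lattice translate of $\{\sum_jn_jp_j:n_j\in\{0,1\}\}$. Its bonds form two adjacent triangles if $d=2$, and a regular octahedron with two attached tetrahedra if $d=3$. In both cases, a field whose elongations vanish on the cell is a rigid motion there. The same holds on boxes, since adjacent cells share $d$ affinely independent points.

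By finite dimensionality, the multilinear interpolation $\tilde v$ of a field $v$ therefore satisfies $|\D(\tilde v)|\lesssim\sum_e|D_ev|$ on each cell, the sum running over the bonds of that cell. Korn's inequality gives
\begin{equation}\label{eq:kper}
\sum_{x\in\T_N}|\nabla v(x)|^2\lesssim\sum_e(D_ev)^2.
\end{equation}
Set $[v]_q:=(|B_\ell|^{-1}\sum_{B_\ell}|v|^q)^{1/q}$. If $v$ is orthogonal to rigid motions in $\ell^2(B_\ell)$, the inequalities of Korn and Sobolev likewise give
\begin{equation}\label{eq:kbox}
\ell^{-1}[v]_3+\Big(\ell^{-d}\int|\nabla\tilde v|^{3/2}\Big)^{2/3}\lesssim\Big(\ell^{-d}\sum_{e\subset B_\ell}|D_ev|^{3/2}\Big)^{2/3}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
The $N$ gaps along a closed lattice line sum to $N$. On $K_N$ this gives $\sum_eg_e^2\lesssim N^{d+1}$, so $\max|\nabla u|^2\lesssim N^{d+1}$ on $2K_N$ by~\eqref{eq:kper}. For $u\in2K_N$, balls that are not joined by a bond thus cannot overlap, and~\eqref{eq:hard} yields $K_N\subset K_N^h$. Conversely, on $2K_N$, condition~\eqref{eq:hard} forces $g_e\ge-ChN^{d+1}$, that is, $u\in(1+ChN^{d+1})K_N$. This set lies in the interior of $2K_N$, so the connected set $K_N^h$ cannot leave it.
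\end{proof}

\subsubsection{Log-concave measures}
Linear images and weak limits of log-concave measures are log-concave. Under such a measure, linear functionals have exponential tails on the scale of their $L^1$ norm. We also use the following results, with universal constants.
\begin{enumerate}[(L1)]
\item A nonnegative log-concave variable $Y$ with mean $1$ satisfies $\Pm(Y\le t)\le Ct$, cf.~\cite{Latala}.
\item A log-concave density on $\R^n$ with differential entropy $H$ is bounded by $e^{n-H}$, cf.~\cite{BM}.
\item If log-concave densities converge weakly to a density, then they converge in $L^1$, cf.~\cite[Proposition~2]{CS}.
\item A log-concave vector $Y$ in $\R^n$, $n\ge2$, satisfies for all Lipschitz $G$, cf.~\cite{Klartag},
\[\operatorname{Var}G(Y)\le C(\log n)\|\operatorname{Cov}Y\|_{\rm op}\,\E|\nabla G(Y)|^2.\]
\end{enumerate}

\subsubsection{Calculus on polytopes}
Let $\sigma_e$ be the surface measure on $K_\Lambda\cap\{g_e=0\}$, divided by $|K_\Lambda|\,|\partial g_e|$. Its mass $\varrho_e$ is the conditional \emph{mean contact force} on $e$. For $W^{1,1}$ vector fields $v$ on $K_\Lambda$, with $v(x):=0$ for $x\notin\Lambda$, the divergence theorem reads
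\begin{equation}\label{eq:div}
\E_\Lambda[\Div v]=-\sum_e\int D_ev\,d\sigma_e.
\end{equation}
Let $n$ and $\Delta$ be the dimension and diameter of $K_\Lambda$. Choosing $v=|G|(u-u^*)$ for a fixed $u^*\in K_\Lambda$, we obtain the trace estimate
\begin{equation}\label{eq:trace}
\sum_eg_e(u^*)\int|G|\,d\sigma_e\le\E_\Lambda\big[n|G|+\Delta|\partial G|\big],
\end{equation}
with equality for $G=1$. Poincar\'e's inequality on convex sets~\cite{PW} gives
\begin{equation}\label{eq:poinc}
\E_\Lambda|G-\E_\Lambda G|^2\le\Delta^2\,\E_\Lambda|\partial G|^2.
\end{equation}
The next lemma takes the place of the Helffer--Sj\"ostrand representation.

\begin{lem}\label{lem:HS}
Let $K\subset\R^n$ be a bounded convex polytope with nonempty interior.
\begin{enumerate}[(i)]
\item Each $F\in L^2(K)$ with zero mean equals $-\Div w$ for some $w\in H^1(K)^n$ with zero normal trace and $\int|\partial w|^2\le\int F^2$.
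\item Each bounded $v\in H^1(K)^n$ with zero normal trace satisfies $\int(\Div v)^2\le\int|\partial v|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For~(i), take $w=\partial\Psi$, where $\Psi$ solves the Neumann problem $-\triangle\Psi=F$. On a convex domain, $\Psi\in H^2$ and $\int|\partial^2\Psi|^2\le\int F^2$, cf.~\cite[Sections~3.1--3.2]{Grisvard}.

For~(ii), note that the faces of codimension at least two have zero $H^1$ capacity. As $v$ is bounded, multiplication by cut-offs reduces the claim to fields that vanish near these faces. By a partition of unity, reflection across facets, and mollification, we may further assume that $v$ is smooth. Then $\int(\Div v)^2-\int\operatorname{tr}((\partial v)^2)$ is the boundary integral of the normal component of $(\Div v)v-(v\cdot\partial)v$. It vanishes because $v$ is tangent and the facets are flat.
\end{proof}

\subsubsection{Gap estimates}
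The following lemma replaces the hardcore assumption on the inclusions in~\cite{DG}.

\begin{lem}\label{lem:gap}
For every set $A$ of bonds, all $s\ge0$, and all $0<t\ll1$,
\[\Pm(g_e\ge s~\forall e\in A)\le e^{-s|A|/4},\qquad\Pm(g_e\le t~\forall e\in A)\le t^{|A|/C}.\]
\end{lem}

\begin{proof}
\step1 Large gaps.\\
For $b=(b_e)_e$, let $\mathcal V(b)$ be the logarithm of the volume of $\{u:\sum_xu(x)=0,~b_e+D_eu\ge0~\forall e\}$. This function is concave by the Brunn--Minkowski inequality, and finite near $b=\one$. It is invariant under the symmetries of the lattice, which act transitively on unoriented bonds. By averaging, it has a supergradient of the form $\beta\one$ at $\one$. Since $\mathcal V(t\one)=\mathcal V(\one)+d(N^d-1)\log t$, we must have
\[\beta=\tfrac2{d+1}(1-N^{-d})\ge\tfrac14.\]
The first probability equals $\exp(\mathcal V(\one-s\one_A)-\mathcal V(\one))\le e^{-\beta s|A|}$.

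\step2 Small gaps.\\
Choose $A'\subset A$ with $|A'|\gtrsim|A|$ such that the points $x_e$, $e\in A'$, are at mutual distance at least $3$. Condition on all coordinates of $u$ except $(\tau_e\cdot u(x_e))_{e\in A'}$. The gaps $(g_e)_{e\in A'}$ are then independent, and uniform on intervals of lengths $l_e\ge\min_{e'\ni x_e}g_{e'}$. As $\E g_{e'}=1$ by stationarity, (L1) gives $\E\log l_e\ge-C$. Conditioning decreases entropy, so the vector $(g_e)_{e\in A'}$ has entropy at least $-C|A'|$. By~(L2) its density is at most $C^{|A'|}$, and the second probability is at most $(Ct)^{|A'|}$.
\end{proof}

Call a path \emph{tight} if at least half of its gaps are at most $\delta$. There are at most $24^n$ ways to choose a path of length $n$ from a given point together with a subset of its bonds. By Lemma~\ref{lem:gap}, we can thus fix $\delta\simeq1$ so that, for any $k$ given points,
\begin{equation}\label{eq:tight}
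\Pm(\text{disjoint tight paths of length $n$ start at these points})\le e^{-nk}.
\end{equation}

\subsubsection{Opening and closing a gap}
Let $\dist_g(e,y)$ be the least total gap along a path from an end of $e$ to $y$.

\begin{lem}\label{lem:move}
Consider a configuration on $\Lb$ with nonnegative gaps, a bond $e$, and $t>0$. There are fields $\psi^\pm$, supported in $\{\dist_g(e,\cdot)<4t\}$ and bounded by $2t$, such that
\[D_e\psi^\pm=\pm t,\qquad D_{e'}\psi^\pm\ge-\tfrac12g_{e'}\quad\text{for all $e'\ne e$}.\]
\end{lem}

\begin{proof}
Write $e=(x,x+\tau)$. Set $\Phi^\pm(y):=\frac{y-x}{|y-x|}$ for $y\ne x$, as well as $\Phi^+(x):=0$ and $\Phi^-(x):=2\tau$. Then $D_e\Phi^\pm=\pm1$, and we claim that $D_{e'}\Phi^\pm\ge0$ for $e'\ne e$. For bonds that avoid $x$, this is the monotonicity of the gradient of the norm. For the other bonds at $x$, it follows from $\tau\cdot\tau'\le\frac12$ for all $\tau'\in\pm\Rc$ different from $\tau$.

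Now take $\psi^\pm:=\zeta\Phi^\pm$ with $\zeta:=(t-\frac14\dist_g(e,\cdot))_+$. The function $\zeta$ equals $t$ at both ends of $e$ and varies by at most $\frac14g_{e'}$ across $e'$. Since $|\Phi^\pm|\le2$, the product rule gives the result.
\end{proof}

Given a constant $C_0$, call a site $z$ \emph{$r$-good} if all gaps in $B_{4r}(z)$ lie in $[r^{-C_0},\sqrt r]$ and if $B_{4r}(z)$ contains no tight path of length $r$.

\begin{lem}\label{lem:good}
For a suitable $C_0\simeq1$, the following hold for all integers $1\ll r\ll N$.
\begin{enumerate}[(i)]
\item Given $k$ sites at mutual distance larger than $8r$, the probability that none is $r$-good is at most $q(r)^k$, where $q(r)\to0$ as $r\uparrow\infty$.
\item If $e\subset B_{2r}(z)$ and $B_{3r}(z)\subset\Lambda$, then for all $G\in W^{1,1}(K_\Lambda)$,
\begin{equation}\label{eq:good}
\E_\Lambda\big[\one_{\{z\text{ is $r$-good}\}}|G|\big]\lesssim_r\int|G|\,d\sigma_e+\sum_{y\in B_{3r}(z)}\E_\Lambda|\partial_yG|.
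\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
A site can fail to be good for three reasons, so at least $k/3$ of the sites fail for the same one. Lemma~\ref{lem:gap} and~\eqref{eq:tight} then give~(i) with
\[q(r)^3=Cr^d\big(r^{-C_0/C}+e^{-\sqrt r/4}+e^{-r}\big),\]
which tends to $0$ if $C_0$ is large.

For~(ii), let $z$ be $r$-good and take the field $\psi^-$ of Lemma~\ref{lem:move} with $t=2\sqrt r$. A path from $e$ that leaves $B_{3r}(z)$ has total gap at least $\delta r/2\ge4t$, so $\psi^-$ is supported in $B_{3r}(z)$. In $u+\psi^-$, the gap of $e$ is at most $-\sqrt r$, while all other gaps in $B_{4r}(z)$ are at least $\frac12r^{-C_0}$. These signs are preserved if we round the values of $\psi^-$ to a grid of mesh $\frac1{10}r^{-C_0}$.

Hence there is a deterministic family of $O_r(1)$ fields, supported in $B_{3r}(z)$, with the following property: whenever $z$ is $r$-good, one of them, say $\psi$, is such that the segment $[u,u+\psi]$ leaves $K_\Lambda$ at a point $u'$ of $\{g_e=0\}$. For fixed $\psi$, bound $|G(u)|$ by $|G(u')|$ plus the variation of $G$ along $[u,u']$, and integrate over all such $u$. By Fubini's theorem, the first term contributes at most $|D_e\psi|\int|G|\,d\sigma_e$, and the second at most $\E_\Lambda|\psi\cdot\partial G|$.
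\end{proof}

\subsection{Proof of Theorem~\ref{th:korn}}
Fix $r\simeq1$ such that Lemma~\ref{lem:good} applies and $3^dq(r)^{17^{-d}}\le\frac12$. Let $\Lambda=B_R(x)$ with $R_0\le R\le N/4$, where $R_0\simeq1$ is large.

The points of $x+r\Lb$ are called \emph{nodes}, and two nodes are adjacent if they are at distance $r$. A \emph{crossing} is a sequence of distinct, successively adjacent nodes that starts at $x$ and stops on first leaving $B_{R/2}(x)$. A node $z$ is \emph{loaded} if $\varrho_e\ge R^{-4}$ for all $e\subset B_{2r}(z)$. We say that $\Lambda$ is \emph{regular} if
\begin{enumerate}[(a)]
\item $K_\Lambda$ has diameter at most $R^4$;
\item $\max_{K_\Lambda}g_e\ge1$ for all $e\subset B_{3R/4}(x)$;
\item every crossing contains a loaded node.
\end{enumerate}
This depends only on the values of $u$ on $B_{R+1}(x)\setminus\Lambda$. Let $r_*(x)$ be the least integer $R\in[R_0,N/4]$ such that $B_R(x)$ is regular, and $r_*(x):=\infty$ if there is none.

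\step1 Proof of~\eqref{eq:tail}.\\
We show that each of (a), (b), (c) fails with probability $O(e^{-R/C})$.

By Lemma~\ref{lem:gap}, we may assume that all bonds meeting $\Lambda$ have gap at most $R$. Along a lattice line in a direction $\tau\in\Rc$, the sum of these gaps is $O(R^2)$, and it is constant on $K_\Lambda$. Each $\tau\cdot u(y)$ therefore varies by $O(R^2)$ on $K_\Lambda$. The diameter is thus $O(R^{2+d/2})$, which gives~(a).

By~\eqref{eq:tight}, we may assume that no tight path of length $\lfloor R/4\rfloor$ starts in $\Lambda$. For $e\subset B_{3R/4}(x)$, the field $\psi^+$ of Lemma~\ref{lem:move} with $t=1$ is then supported in $\Lambda$, which gives~(b).

Let $\mathcal A$ be the event that every crossing contains an $r$-good node. A crossing has at least $R/(2r)$ nodes, and any $n$ nodes include $17^{-d}n$ nodes at mutual distance larger than $8r$. The choice of $r$ thus gives $\Pm(\mathcal A^c)\lesssim e^{-R/C}$. By Markov's inequality, we may assume that $\E_\Lambda\one_{\mathcal A}\ge\frac12$. Each crossing then contains a node that is good with conditional probability at least $1/(2|\Lambda|)$. This node is loaded, by~\eqref{eq:good} with $G=1$.

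\step2 Proof that, if $\Lambda$ is regular and $w$ is admissible in $\Lambda$,
\begin{equation}\label{eq:loc}
\E_\Lambda|D_ew|^2\le R^C\,\E_\Lambda|\partial w|^2\qquad\text{for all $e$ with $x_e=x$}.
\end{equation}
Set $\eta^2:=\E_\Lambda|\partial w|^2$ and $\bar w:=\E_\Lambda w$. By~(a) and~\eqref{eq:poinc} we have $\E_\Lambda|w-\bar w|^2\le R^8\eta^2$, so it suffices to estimate the elongations of $\bar w$. Let $e\subset B_{3R/4}(x)$, and apply~\eqref{eq:trace} at a point $u^*$ provided by~(b), first with $G=1$ and then with $G=D_e(w-\bar w)$. As $D_ew$ vanishes $\sigma_e$-almost everywhere, we obtain
\begin{equation}\label{eq:force}
\varrho_e\le R^C,\qquad\varrho_e|D_e\bar w|\le R^C\eta.
\end{equation}
If $x$ is loaded, this proves~\eqref{eq:loc}.

Otherwise, let $\mathcal C$ be the cluster of unloaded nodes containing $x$. By~(c) it lies in $B_{R/2}(x)$. Identify the nodes with $\Z^d$, and let $\mathcal O$ be the infinite nearest-neighbor component of the complement of $\mathcal C$. The set $\mathcal S$ of nodes of $\mathcal O$ that are adjacent to $\mathcal C$ is connected~\cite{Timar}, and all its nodes are loaded. By~\eqref{eq:force} and the rigidity of boxes, $\bar w$ is within $R^C\eta$ of a rigid motion on each $B_{2r}(z)$, $z\in\mathcal S$. The boxes of adjacent nodes share a cell. Comparing successive rigid motions along $\mathcal S$, we find a single one, $\pi$, such that
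\begin{equation}\label{eq:shell}
|\bar w-\pi|\le R^C\eta\qquad\text{on }\bigcup_{z\in\mathcal S}B_{2r}(z).
\end{equation}

We now propagate this bound to the inside of the shell. Let $U$ be the union of the blocks $z+\{\sum_jn_jp_j:0\le n_j<r\}$ over all nodes $z\notin\mathcal O$. Every bond with exactly one end in $U$ lies in the set in~\eqref{eq:shell}. Indeed, it joins the blocks of two adjacent nodes, exactly one of which is in $\mathcal O$, and a shortest nearest-neighbor path between these two nodes meets $\mathcal S$.

Set $v:=\one_U(\bar w-\pi)$. Then $\varrho_e|D_ev|\le R^C\eta$ for all bonds: for $e\subset U$ this is the second bound in~\eqref{eq:force}, and for bonds leaving $U$ it follows from the first one and~\eqref{eq:shell}. Since $v$ is constant on $K_\Lambda$, applying~\eqref{eq:div} to the vector field $(v\cdot(u-u^*))v$, for any fixed $u^*\in K_\Lambda$, gives
\[|v|^2=-\sum_eD_ev\int v\cdot(u-u^*)\,d\sigma_e\le R^4|v|\sum_e\varrho_e|D_ev|.\]
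Hence $|v|\le R^C\eta$. As $x\in U$, this and~\eqref{eq:shell} yield~\eqref{eq:loc}.

\step3 Conclusion.\\
The last assertion of the theorem follows by summing~\eqref{eq:loc} over $R$. Next, if $B_R(x_e)\subset Q$, then H\"older's inequality, \eqref{eq:tail}, and~\eqref{eq:loc} give
\[\|\one_{\{r_*(x_e)=R\}}D_ew\|_{3/2}\lesssim e^{-R/C}\,\Ec_{B_R(x_e)}(w)^{1/2}.\]
We sum over $R$, use the Cauchy--Schwarz inequality, and sum over $e$. Each term of $\Ec_Q(w)$ appears in $O(R^d)$ boxes of radius $R$, so this proves~\eqref{eq:korn} for boxes.

On the torus, it remains to treat the event $\{r_*(x_e)=\infty\}$, which has probability $O(e^{-N/C})$. The diameter of $K_N$ is at most $N^C$. Moreover, \eqref{eq:trace} with $u^*=0$ and $G=1$ gives $\varrho_e=\beta\ge\frac14$ by symmetry. The argument for~\eqref{eq:force} then yields $\E|D_ew|^2\le N^C\Ec_{\T_N}(w)$, and H\"older's inequality completes the proof.\qed

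\section{Displacement estimates}

We now prove Theorem~\ref{th:var}. The lower bound requires admissible test fields. These are provided by the following counterpart of the truncation $T_0$ of~\cite{DG}. Let $\lambda(x)$ be the largest length of a tight path starting at $x$. By~\eqref{eq:tight}, we have $\Pm(\lambda(x)\ge n)\le2e^{-n}$.

\begin{lem}[Truncation on contact clusters]\label{lem:trunc}
Let $Q$ be a box or the torus, and let $\phi:Q\to\R$ be deterministic and vary by at most $L$ across each bond. There is a random function $T[\phi]:Q\to\R$, Lipschitz in $u$, such that for all $x\in Q$ and all bonds $e=(x,x')\subset Q$,
\begin{gather*}
|T[\phi](x')-T[\phi](x)|\le2L\min(1,g_e/\delta),\\
|T[\phi](x)-\phi(x)|\le L\lambda(x),\qquad|\partial T[\phi](x)|^2\lesssim L^2\lambda(x).
\end{gather*}
In particular, $T[\phi]$ is constant on each cluster of touching spheres in $Q$.
\end{lem}

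\begin{proof}
Set
\[T[\phi](x):=\min_\gamma\Big(\phi(y_\gamma)+2L\sum_{e\in\gamma}\min(1,g_e/\delta)\Big),\]
where $\gamma$ runs over the paths in $Q$ starting at $x$, including the trivial one, and $y_\gamma$ is the endpoint of $\gamma$. The first estimate is the triangle inequality. Comparison with the trivial path shows that a minimizer satisfies $\sum_{e\in\gamma}\min(1,g_e/\delta)\le\frac12|\gamma|$. It is therefore tight, so $|\gamma|\le\lambda(x)$, which gives the second estimate. Almost everywhere, the derivative of the minimum is that of a minimizing term, and its squared norm is $O(L^2|\gamma|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:var}]
\step1 Upper bounds.\\
Let $F=\sum_ea_eD_eu$, which is centered by stationarity. Lemma~\ref{lem:HS}(i) and an integration by parts give a field $w$, admissible in $\T_N$, such that
\begin{equation}\label{eq:HS}
\Ec_{\T_N}(w)\le\E F^2=\sum_ea_e\,\E D_ew.
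\end{equation}
By~\eqref{eq:korn}, it follows that $\E F^2\lesssim\sum_ea_e^2$. By~\eqref{eq:kper} and duality, $\sum_xa(x):\nabla u(x)$ is of this form, with $\sum_ea_e^2\lesssim\sum_x|a(x)|^2$. This proves the first bound in~\eqref{eq:var}. Taking plane waves for $a$ gives $\E|\hat u(k)|^2\lesssim|k|^{-2}$.

\step2 Lower bounds.\\
Let $\phi(x)=\cos(k\cdot x)$, let $\xi$ be a unit vector, and set $F:=\sum_x\phi(x)\,\xi\cdot u(x)$. Let $v$ be $T[\phi]\xi$ minus its spatial mean, with $L=|k|$. This is a Lipschitz vector field on $K_N$ with zero normal trace. Lemmas~\ref{lem:trunc} and~\ref{lem:HS}(ii) give
\[N^d\big(\tfrac12-C|k|\big)\le\E[v\cdot\partial F]=-\E[F\Div v]\lesssim|k|N^{d/2}\|F\|_2.\]
As $|F|\le N^{d/2}|\hat u(k)|$, this is the claim for $|k|\ll1$.

For the other $k$, condition on $u$ outside a set of $\simeq N^d$ sites, no two of which share a bond. The remaining displacements are independent, and each $u(x)$ is uniform on a set containing a ball of radius $\min_{e\ni x}g_e$. By~(L1), this gives $\E|\hat u(k)|^2\gtrsim1$.

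The last two estimates of the theorem follow from Plancherel's identity and the usual estimates for the Green function of the torus.
\end{proof}

\section{Thermodynamic limit}\label{sec:lim}

We show that convex subsets of $K_N$ of nearly maximal entropy have nearly the same local statistics as $K_N$, and we build such subsets out of smaller tori. The proof also yields a law of large numbers: for all $G\in L^1(\mu)$,
\begin{equation}\label{eq:LLN}
\Big\|\frac1n\sum_{j=1}^na_j\big(G(u(\cdot+z_j))-\E G\big)\Big\|_1\longrightarrow0\qquad\text{as $n\uparrow\infty$},
\end{equation}
uniformly over distinct points $z_j\in\Lb$ and weights $|a_j|\le1$.

\begin{proof}[Proof of Theorem~\ref{th:lim}]
\step1 Stability.\\
Let $K'\subset K_N$ be a convex body with $\log(|K_N|/|K'|)\le\eta N^d$, where $\eta\le1$. Let $u\mapsto u+W(u)$ be the Brenier map from $\mu_N$ to the uniform measure on $K'$. We claim that, for $1\ll r\ll N$,
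\begin{equation}\label{eq:stab}
N^{-d}\sum_e\E\min(1,|D_eW|)\le C_r\sqrt\eta+Cq(r).
\end{equation}
Between uniform measures on convex bodies, the Brenier map is smooth in the interior and continuous up to the boundary~\cite{Caff}. Its derivative is symmetric, with eigenvalues $t_i>0$ whose product is $|K'|/|K_N|$. The divergence theorem on $sK_N$, $s\uparrow1$, shows that $\sum_it_i$ is integrable, so $W\in W^{1,1}(K_N)$. On $\{g_e=0\}$, we have $D_eW=g_e(u+W)\ge0$. Hence~\eqref{eq:div} gives
\[\E\sum_i(t_i-1-\log t_i)+\sum_e\int|D_eW|\,d\sigma_e\le\eta N^d.\]
Since $|t-1|\lesssim\sqrt\eta+\eta^{-1/2}(t-1-\log t)$, we deduce $\E\sum_i|t_i-1|\lesssim\sqrt\eta N^d$. A symmetric matrix $J$ satisfies $|J_{ab}|\le\frac12(|J|_{aa}+|J|_{bb})$, where $|J|=\sqrt{J^2}$. Applied to $J=\partial W$, this yields
\[\sum_x\sum_{y\in B_{4r}(x)}\E|\partial_yW(x)|\lesssim_r\sqrt\eta N^d.\]
The claim now follows from Lemma~\ref{lem:good} with $\Lambda=\T_N$, $z=x_e$, and $G=D_eW$.

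\step2 Comparison of two tori.\\
In this step, $o(1)$ refers to the limit $N\uparrow\infty$ followed by $M\uparrow\infty$. Set $s_N:=N^{-d}\log|K_N|$. The increments along a spanning tree have bounded second moments, so $s_N\le C$ by subadditivity of entropy.

Identify $\T_M$ with $P:=\{\sum_jn_jp_j:0\le n_j<M\}$, and set
\[\zeta(x):=\min\big(1-M^{-1/8},\,M^{-3/4}\dist(x,P^c)\big).\]
Place $(\lfloor N/M\rfloor-1)^d$ disjoint copies of $P$ in $\T_N$. On each copy, independently, choose a field $\zeta(u+c)$ with
\[u\in K_M,\qquad\max|u|\le\sqrt M,\qquad c\in[0,1]^d.\]
On the remaining sites choose values of norm at most $\frac14$, and fix one of them to be $0$. Inside a copy, the gaps are at least $M^{-1/8}-CM^{-1/4}>0$. All other gaps are at least $\frac12$, since the field is $O(M^{-1/4})$ on the boundary of each copy. After subtracting spatial means, these fields thus form a convex body $K'\subset K_N$.

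By Theorem~\ref{th:var} and log-concavity, $\mu_M(\max|u|\le\sqrt M)\to1$. Also $M^{-d}\sum_P|\log\zeta|\to0$, and subtracting the mean has a Jacobian that is a fixed power of $N$. Therefore
\[s_N\ge N^{-d}\log|K'|\ge s_M-o(1).\]
It follows that $s_N$ has a finite limit, and that Step~1 applies with $\eta=o(1)$. The gaps have bounded fourth moments on both $K_N$ and $K'$. Hence~\eqref{eq:stab}, with $r\uparrow\infty$ last, and~\eqref{eq:kper} give $N^{-d}\sum_x\E|\nabla W(x)|^2=o(1)$.

Let $G$ be a bounded Lipschitz local function. By the above, the spatial average of its translates has the same mean on $K_N$ and on $K'$, up to $o(1)$. The first mean is $\mu_N(G)$. The second is $\mu_M(G)+o(1)$, since $\zeta=1-M^{-1/8}$ on all but a vanishing fraction of $P$. So $\mu_N(G)$ is a Cauchy sequence. As the increments are tight, $\mu_N$ converges weakly to a stationary measure $\mu$.

\step3 Properties of the limit.\\
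By Lemma~\ref{lem:gap}, all gaps are $\mu$-almost surely positive. The uniform measure on $K_\Lambda$ depends continuously on the boundary values wherever $K_\Lambda$ has nonempty interior, so $\mu$ is a Gibbs measure. In particular, $(u(x)-u(0))_{x\in B_R\setminus\{0\}}$ has a density, and~(L3) gives convergence in total variation.

The first bound in~\eqref{eq:var} passes to $\mu$. If $G$ is bounded, Lipschitz, and local, the average in~\eqref{eq:LLN} is an $O_G(n^{-1/2})$-Lipschitz function of $O_G(n)$ entries of $\nabla u$. These entries form a log-concave vector with bounded covariance operator. By~(L4), the variance of the average is $O_G(n^{-1}\log n)$. By density, \eqref{eq:LLN} follows for all $G\in L^1(\mu)$, and it implies ergodicity.
\end{proof}

\section{Homogenization and Gaussian limit}

This last section contains the proof of Theorem~\ref{th:clt}. Unless stated otherwise, we work under $\mu$. By Theorem~\ref{th:lim}, the bounds~\eqref{eq:tail} and~\eqref{eq:tight} pass to $\mu$, so Theorem~\ref{th:korn} and Lemma~\ref{lem:trunc} hold in all boxes with the same proofs.

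\subsection{Cell problem and correctors}
For a box $Q$ and a symmetric matrix $S$, set
\[\Lc_Q(S,w):=\sum_eS_{\tau_e}\E[\theta_e^QD_ew].\]
We maximize $2\Lc_Q(S,w)-\Ec_Q(w)$ over admissible fields. This can be done separately on each polytope $K_Q$. Indeed, by Rellich's theorem, $\E_Q|\partial w|^2$ is coercive on the orthogonal complement of the admissible fields that are constant on $K_Q$. The linear term is controlled by the last assertion of Theorem~\ref{th:korn}.

We obtain a local maximizer $w_Q^S$, which is linear in $S$ and is the same function under $\mu$ and $\mu_N$. It satisfies $\E_Q|\partial w_Q^S|^2\lesssim_Q|S|^2$ and
\begin{equation}\label{eq:EL}
\Lc_Q(S,w)=\E[\partial w_Q^S:\partial w]
\end{equation}
for all admissible $w$ of finite energy. Define a symmetric linear map $b_m$ on symmetric matrices by
\[S:b_mS:=|B_m|^{-1}\Ec_{B_m}(w_{B_m}^S).\]
By~\eqref{eq:korn} and~\eqref{eq:EL}, we have $0\le b_m\le C$.

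Now let $Q:=B_{2\ell}$, and let $Q'$ run over the translates of $B_m$ by $(2m+1)\Lb$ that lie in $Q$. Let $\Gamma^S(x,y):=\partial_yw_{Q'}^S(x)$ if $x,y$ belong to the same $Q'$, and $\Gamma^S(x,y):=0$ otherwise. Finally, let $Z:=(T[x_i])_{1\le i\le d}$ be the truncation in $Q$ of the Cartesian coordinates, with $L=1$.

\begin{prop}[Cell formula]\label{prop:cell}
The limit $b:=\lim_mb_m$ exists and is positive definite, and we set $\Cb:=b^{-1}$. In addition,
\begin{equation}\label{eq:block}
\lim_{m\uparrow\infty}\limsup_{\ell\uparrow\infty}\,|Q|^{-1}\E|\partial w_Q^S-\Gamma^S|^2=0.
\end{equation}
\end{prop}

For a matrix $A$, define on $B_\ell$
\[w^A:=w_Q^{\Cb A^{\rm sym}}+A^{\rm skew}x-\pi^A,\qquad\chi^A:=w^A-AZ.\]
Here $\pi^A$ is the random rigid motion that makes $w^A-Ax$ orthogonal to rigid motions in $\ell^2(B_\ell)$. The \emph{corrector} $\chi^A$ is linear in $A$ and satisfies~\eqref{eq:rigid} for all $e\subset B_\ell$. We write $\chi$ for the family of the $\chi^A$ as $A$ runs over a basis. Below, $\partial$ includes all $\partial_y$ with $y\in Q$. Let $\Gc$ be the event that $\theta_e^Q=1$ for all $e\subset B_\ell$. By~\eqref{eq:tail}, we have $\Pm(\Gc^c)\lesssim e^{-\ell/C}$.

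\begin{prop}[Corrector estimates]\label{prop:cor}
The following hold as $\ell\uparrow\infty$.
\begin{enumerate}[(i)]
\item The variables $\ell^{-d}\sum_{x\in B_\ell}|\partial\chi(x)|^2$ are uniformly integrable.
\item Let $A\in C_c(\R^d)^{d\times d}$. If $\e\simeq_A1/\ell$ and $A(\e x)=0$ for $\|x\|\ge\ell/2$, then
\[c_\e^2\sum_{x\in B_\ell}\E|\partial w^{A(\e x)}(x)|^2\longrightarrow\int_{\R^d}A^{\rm sym}:\Cb A^{\rm sym}.\]
\item We have $\|\one_\Gc[\chi]_3\|_{3/2}\lesssim\ell$, and $\ell^{-1}[\chi]_2\to0$ in probability.
\end{enumerate}
\end{prop}

The two propositions are proved in Sections~\ref{sec:cell} and~\ref{sec:cor}.

\subsection{Proof of Theorem~\ref{th:clt}}
Constants may now depend on the test functions.

\step1 Reduction to $f=\Cb\D(\varphi)$ with $\varphi\in C_c^\infty(\R^d)^d$.\\
By Korn's inequality and the Lax--Milgram theorem, any $f$ is an $L^2$ limit of fields $\Cb\D(\varphi)+f_0$ with $f_0$ divergence-free. By density, we can take
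\[f_0=\sum_{j,l=1}^d(p_l\cdot\nabla)\varsigma^{jl}\otimes p_j,\qquad\varsigma^{jl}=-\varsigma^{lj}\in C_c^\infty(\R^d)^d.\]
If the derivatives in $f_0$ are replaced by backward difference quotients of step $\e$, then $F_\e(f_0)$ vanishes by summation by parts. Hence $\|F_\e(f_0)\|_2=O(\e)$ by~\eqref{eq:var}. Adding $f_0$ does not change $\Sigma$. Finally, $\Sigma(f)^{1/2}$ and $\limsup_\e\|F_\e(f)\|_2$ are seminorms bounded by $C\|f\|_{L^2}$. This proves the reduction.

From now on $f=\Cb\D(\varphi)$, so that $\Sigma:=\Sigma(f)=\int\D(\varphi):\Cb\D(\varphi)$. For $\tau_e=p_j-p_i$, we have $D_eu=\tau_e\cdot\nabla u(x_e-p_i)\tau_e$. By~\eqref{eq:var} again, we may thus replace $F_\e(f)$ by
\[F:=c_\e\sum_ef_{\tau_e}(\e x_e)D_eu.\]

\step2 Proof that
\begin{equation}\label{eq:upper}
\limsup_{\e\downarrow0}\E F^2\le\Sigma.
\end{equation}
Fix $\e$ and $m\le1/\e$, and work first under $\mu_N$ with $N$ large. The field $w$ in~\eqref{eq:HS} satisfies $\Ec_{\T_N}(w)\lesssim1$ and
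\[\E F^2\le2c_\e\sum_ef_{\tau_e}(\e x_e)\E D_ew-\Ec_{\T_N}(w).\]
Cover the support of $f(\e\cdot)$ by disjoint translates $Q'$ of $B_m$, with centers $x_{Q'}$. For $x_e\in Q'$, we replace $f(\e x_e)$ by $f(\e x_{Q'})$ and insert the factor $\theta_e^{Q'}$. By~\eqref{eq:tail},
\begin{equation}\label{eq:layer}
\sum_{e:\,x_e\in Q'}\|1-\theta_e^{Q'}\|_3^2\lesssim m^{-1}|Q'|.
\end{equation}
By H\"older's inequality and~\eqref{eq:korn} on the torus, the total error is thus $O(m\e+m^{-1/2})$. Superadditivity of the energy and the definition of the cell problem then give
\[\E F^2\le c_\e^2\sum_{Q'}\Ec_{Q'}\big(w_{Q'}^{f(\e x_{Q'})}\big)+O(m\e+m^{-1/2}).\]
Each energy on the right is the expectation of a bounded local function. By Theorem~\ref{th:lim} and Fatou's lemma, the inequality passes to $\mu$. Letting $\e\downarrow0$ and then $m\uparrow\infty$ gives the bound $\int f:bf=\Sigma$.

\step3 Truncated two-scale expansion.\\
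Choose $\ell\simeq1/\e$ such that $\varphi(\e x)=0$ for $\|x\|\ge\ell/2$, and fix $\alpha\in(0,1)$. Let $\vartheta:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[\Theta:=\vartheta(X_1)\vartheta(X_2),\qquad X_1:=\ell^{-1/2}\max_{x\in Q}|Z(x)-x|,\qquad X_2:=(\alpha\ell)^{-1}[\chi]_2.\]
Lemma~\ref{lem:trunc} gives $\Pm(X_1\ge1)\lesssim e^{-\sqrt\ell/C}$, and Proposition~\ref{prop:cor}(iii) gives $\Pm(X_2\ge1)\to0$. Define
\[v(x):=c_\e\Theta\Big(\e^{-1}\varphi(\e Z(x))+\chi^{\nabla\varphi(\e Z(x))}(x)\Big)\qquad\text{for $x\in B_\ell$},\]
and $v(x):=0$ elsewhere. Thanks to $\Theta$, this field is bounded, belongs to $H^1(K_Q)$, and vanishes outside $B_{3\ell/4}$. If $e\subset B_\ell$ and $g_e=0$, then $Z$ takes the same value at both ends of $e$, and therefore $D_ev=0$. Thus $v$ has zero normal trace on the whole boundary of $K_Q$. We claim that, as $\e\downarrow0$,
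\begin{equation}\label{eq:test}
\Ec_Q(v)\le\Sigma+C\sqrt\alpha+o(1),\qquad\|v\cdot\partial F-\Sigma\|_1\le C\alpha+o(1).
\end{equation}

For the second bound, summation by parts gives
\[v\cdot\partial F=-\e c_\e\sum_x\big(\Div f(\e x)+O(\e)\big)\cdot v(x).\]
On $\{\Theta>0\}$, we have $\e|Z-x|\lesssim\ell^{-1/2}$ and $\e[\chi]_2\lesssim\alpha$. Hence $v\cdot\partial F=\Theta(\Sigma+O(\alpha)+o(1))$, with deterministic error bounds. It remains to recall that $\Theta\to1$ in probability.

For the first bound, we differentiate and use $AZ+\chi^A=w^A$. This gives $\partial v=c_\e(I_1+I_2+I_3)$, where
\begin{gather*}
I_1(x)=\Theta\,(\partial w^A)(x)\big|_{A=\nabla\varphi(\e Z(x))},\\
|I_2(x)|\lesssim\Theta\,\ell^{-1}|\chi(x)|\lambda(x)^{1/2},\qquad|I_3(x)|\lesssim(\ell+|\chi(x)|)\,|\partial\Theta|.
\end{gather*}
In $I_1$, we can replace $\nabla\varphi(\e Z(x))$ by $\nabla\varphi(\e x)$, since they differ by $O(\ell^{-1/2})$ on $\{\Theta>0\}$. Proposition~\ref{prop:cor}(ii) then yields $c_\e^2\,\E\sum_x|I_1|^2\le\Sigma+o(1)$.

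For $I_2$, we use H\"older's inequality on $B_\ell$, the bound $\Theta[\chi]_2\le2\alpha\ell$, and Proposition~\ref{prop:cor}(iii):
\[c_\e^2\,\E\sum_x|I_2|^2\lesssim\alpha\ell^{-1}\,\E\big[\one_\Gc[\chi]_3[\lambda]_6\big]+\E\big[\one_{\Gc^c}\max_Q\lambda\big]\lesssim\alpha+o(1).\]
For $I_3$, the chain rule gives
\[c_\e^2\,\E\sum_x|I_3|^2\lesssim\ell^2\,\E|\partial\Theta|^2\lesssim\ell\,\E\big[\one_{\{X_1\ge1\}}\max_Q\lambda\big]+\alpha^{-2}\,\E\Big[\one_{\{X_2\ge1\}}\ell^{-d}\sum_{x\in B_\ell}|\partial\chi(x)|^2\Big].\]
Both terms tend to $0$, the second by Proposition~\ref{prop:cor}(i). This proves~\eqref{eq:test}.

\step4 Conclusion.\\
Let $Y:=-\Div v$, the divergence being taken on $K_Q$. Lemma~\ref{lem:HS}(ii) gives $\E Y^2\le\Ec_Q(v)$, and integration by parts gives
\[\E[YF]=\E[v\cdot\partial F],\qquad\E[Ye^{itF}]=it\,\E[(v\cdot\partial F)e^{itF}].\]
Expanding the square and using~\eqref{eq:upper} and~\eqref{eq:test}, we find $\E(Y-F)^2\le C\sqrt\alpha+o(1)$. The characteristic function $\Xi_\e(t):=\E e^{itF}$ therefore satisfies
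\[|\Xi_\e'(t)+\Sigma t\,\Xi_\e(t)|\le\|Y-F\|_1+|t|\,\|v\cdot\partial F-\Sigma\|_1\le(1+|t|)\big(C\alpha^{1/4}+o(1)\big).\]
The left-hand side does not depend on $\alpha$, so it tends to $0$ locally uniformly in $t$. Hence $\Xi_\e(t)\to e^{-\Sigma t^2/2}$. Moments converge as well, since the variables $F_\e(f)$ are log-concave and bounded in $L^2$.\qed

\subsection{Proof of Proposition~\ref{prop:cell}}\label{sec:cell}
Let $|S|=1$ and $w:=w_Q^S$, so that $\Ec_Q(w)\lesssim|Q|$. Set $\theta_e':=\sum_{Q'}\theta_e^{Q'}\le\theta_e^Q$. By H\"older's inequality, \eqref{eq:korn}, and~\eqref{eq:layer},
\begin{equation}\label{eq:err}
\sum_e\|(\theta_e^Q-\theta_e')D_ew\|_1\lesssim\omega\,|Q|,\qquad\omega:=\big(\tfrac1m+\tfrac m\ell\big)^{1/2}.
\end{equation}
Using~\eqref{eq:EL} in each $Q'$, we deduce $\Lc_Q(S,w)=\E[\Gamma^S:\partial w]+O(\omega|Q|)$. Hence
\[|Q|\,S:b_{2\ell}S=2\Lc_Q(S,w)-\Ec_Q(w)=\E|\Gamma^S|^2-\E|\partial w-\Gamma^S|^2+O(\omega|Q|).\]
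Since $\E|\Gamma^S|^2\le|Q|\,S:b_mS$ by stationarity, this gives
\[0\le|Q|^{-1}\E|\partial w-\Gamma^S|^2\le S:(b_m-b_{2\ell})S+C\omega.\]
The same argument applies to boxes of odd radius. Thus $\limsup_nS:b_nS\le S:b_mS+Cm^{-1/2}$ for all $m$. It follows that $b_m$ converges and that~\eqref{eq:block} holds.

To prove positivity, we test the cell problem with $SZ$. By Lemma~\ref{lem:trunc}, this field is admissible, has energy $O(|Q|)$, and has bounded elongations. By~\eqref{eq:layer}, removing the factors $\theta_e^Q$ from $\Lc_Q(S,SZ)$ costs $o(|Q|)$. The resulting sum over $e\subset Q$ telescopes along lattice lines, and $\E|Z(x)-x|\lesssim1$. Therefore
\[\Lc_Q(S,SZ)=|Q|\sum_{\tau\in\Rc}S_\tau\,\tau\cdot S\tau+o(|Q|)=|Q|+o(|Q|).\]
By~\eqref{eq:EL} and the Cauchy--Schwarz inequality, $S:bS\gtrsim1$.\qed

\subsection{Proof of Proposition~\ref{prop:cor}}\label{sec:cor}
For skew-symmetric $A$, we have $w^A=Ax$, which does not depend on $u$. All contributions of $Z-x$ are controlled by Lemma~\ref{lem:trunc} and the moments of $\lambda$. It therefore suffices to study $w^A$ for symmetric $A$. We set $S:=\Cb A$ and $w:=w_Q^S$.

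\step1 Proof of (i) and (ii).\\
Let $\Pi$ be the orthogonal projection of $\ell^2(B_\ell)^d$ onto rigid motions, so that $\partial_y\pi^A=\Pi\partial_yw$. Rigid motions have an orthonormal basis bounded by $C\ell^{-d/2}$. Hence $|\Pi a|^2\lesssim(m/\ell)^d|a|^2$ whenever $a$ is supported in a single $Q'$. We apply this to $\Gamma^S(\cdot,y)$ and use~\eqref{eq:block} for the remainder, which gives
\[\sum_{x\in B_\ell}\E|\partial\pi^A(x)|^2=o(\ell^d).\]
By~\eqref{eq:block} and~\eqref{eq:LLN}, the variables $|Q|^{-1}|\partial w|^2$ converge in $L^1$ to the constant $S:bS$. This proves~(i).

For~(ii), the last display and~\eqref{eq:block}, used for a basis of matrices, allow us to replace $\partial w^{A(\e x)}(x)$ by $\Gamma^{\Cb A^{\rm sym}(\e x)}(x,\cdot)$. We then freeze $A(\e\cdot)$ on each $Q'$. As $\ell\uparrow\infty$, the resulting Riemann sum tends to $\int\Cb A^{\rm sym}:b_m\Cb A^{\rm sym}$, and we let $m\uparrow\infty$.

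\step2 Proof of (iii).\\
Set $v:=w^A-Ax$. On $\Gc$, we have $D_ev=\theta_e^QD_ew-\tau_e\cdot A\tau_e$ for all $e\subset B_\ell$. By~\eqref{eq:korn},
\[\E\Big[\one_\Gc\,\ell^{-d}\sum_{e\subset B_\ell}|D_ev|^{3/2}\Big]\lesssim|A|^{3/2}.\]
With~\eqref{eq:kbox}, this proves the first claim in~(iii). It also shows that the functions $V_\ell:=\one_\Gc\,\ell^{-1}\tilde v(\ell\cdot)$, defined on the convex hull of $B_1$, are bounded in probability in $W^{1,3/2}$. Their laws are thus tight in $L^2$, and it remains to show that every limit point $V$ vanishes.

By~\eqref{eq:err}, by~\eqref{eq:korn} applied to $w-w_{Q'}^S$ in each $Q'$, and by~\eqref{eq:block},
\[\lim_{m\uparrow\infty}\limsup_{\ell\uparrow\infty}\,\ell^{-d}\sum_e\Big\|\theta_e^QD_ew-\sum_{Q'}\theta_e^{Q'}D_ew_{Q'}^S\Big\|_1=0.\]
Fix $\tau\in\Rc$. By~\eqref{eq:EL}, the variable $|Q'|^{-1}\sum_{e:\tau_e=\tau}\theta_e^{Q'}D_ew_{Q'}^S$ has mean $\tau\cdot(b_mS)\tau$, which tends to $\tau\cdot A\tau$ as $m\uparrow\infty$. Together with~\eqref{eq:LLN}, this gives
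\[\one_\Gc\,\ell^{-d}\sum_{e:\,\tau_e=\tau}\phi(x_e/\ell)\,D_ev\longrightarrow0\qquad\text{in $L^1(\mu)$},\]
for every smooth $\phi$ supported in the interior of the convex hull of $B_1$. Summing by parts, we find $\tau\cdot(\nabla V)\tau=0$ in the sense of distributions, almost surely, for all $\tau\in\Rc$. So $V$ is a rigid motion. By the choice of $\pi^A$ it is also orthogonal to rigid motions, and hence $V=0$.\qed

\end{document}
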